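\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=24mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\RG}{\mathscr G(n,r)}
\newcommand{\SR}{\mathcal S_n}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Cube-root fluctuations of the graph distance in random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the random geometric graph with $n$ vertices in a square of area $n$ and radius $r\ge\log^3n$. D\'iaz, Mitsche, Perarnau and P\'erez-Gim\'enez asked for the concentration, expectation and variance of the graph distance between two vertices at Euclidean distance $t$. We show that, apart from rounding and boundary effects, this distance fluctuates around a linear function of $t$ on the scale $t^{1/3}r^{-5/3}$. The upper bound holds with an absolute constant, and the matching lower bound holds up to a power of $\log t$. We deduce that, up to logarithms, long shortest paths wander a distance $t^{2/3}r^{-1/3}$ from the straight line, and that $r=n^{1/10}$ is the threshold for two-point concentration of the diameter. In particular, the graph distance has both exponents predicted by Kardar, Parisi and Zhang.
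\end{abstract}
\maketitle

{\small\textbf{Keywords:} Random geometric graphs, Graph distance, Diameter, KPZ exponents.}

\section{Introduction}

Let $n$ be a positive integer and let $r>0$. The vertex set $V$ of the random geometric graph $G\in\RG$ consists of $n$ independent uniform points of the square $\SR=[-\sqrt n/2,\sqrt n/2]^2$. Two vertices are adjacent when their Euclidean distance $d_E$ is at most $r$. For distinct points $u,v$ of the plane, a \emph{path of length $k$} is a sequence $u=p_0,p_1,\dots,p_k=v$ with $p_1,\dots,p_{k-1}\in V$ and $d_E(p_{i-1},p_i)\le r$ for all $i$. We write $d_G(u,v)$ for the least length of a path. When $u$ and $v$ are vertices, this is the usual graph distance. We let $n\to\infty$ with $r=r(n)$, and ``a.a.s.'' means with probability tending to $1$. See \cite{Penrose} for background.

For large $r$ one has $d_G(u,v)\approx d_E(u,v)/r$. Our aim is to find the size of the random part of $d_G(u,v)$, as a function of both $r$ and $t=d_E(u,v)$.

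\medskip
\emph{Related work.} Upper bounds of order $t/r$ were proved in \cite{Ellis,Friedrich}. D\'iaz, Mitsche, Perarnau and P\'erez-Gim\'enez \cite{DMPP} sharpened them. For $r\ge\log n$ and $t\ge r\log n$, their result places $d_G(u,v)$ in an interval of length $O(1+tr^{-7/3})$ starting at $t/r$. They closed their paper by asking for better concentration bounds, and for the expectation and variance of $d_G(u,v)$ given $t$. For fixed $r$, the limit of $d_G(u,v)/t$ is studied in \cite{DGM}.

Graph distance is a model of planar first-passage percolation. The theory of Kardar, Parisi and Zhang \cite{KPZ} therefore predicts fluctuations of order $t^{1/3}$, and shortest paths that wander a distance of order $t^{2/3}$. Simulations on spatial networks can be found in \cite{KBD,LKV}. The two exponents have been proved in exactly solvable models, such as longest increasing subsequences \cite{BDJ,Johansson}. For rotation-invariant models the available bounds are much weaker. Basu, Sidoravicius and Sly \cite{BSS1,BSS2} obtain variance $O(t^{1-\varepsilon})$ for some small $\varepsilon>0$, in a planar framework designed to include random geometric graphs of fixed radius. Armstrong and Bou-Rabee \cite{AB} prove such a bound for random Riemannian metrics in every dimension. In the other direction, the method of Newman and Piza \cite{NP} gives lower bounds on the variance with exponent at most $1/4$. The predicted variance is $t^{2/3}$.

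\medskip
To exclude boundary effects, fix $0<\eta\le1/4$. Given $u,v$ at distance $t>r$, consider the rhombus that has $uv$ as one diagonal and whose other diagonal has length $\eta t$. Let $Q$ be the set of its points at distance at least $r/4$ from both $u$ and $v$. We call the pair \emph{$\eta$-interior} if $Q\subseteq\SR$. For example, opposite corners of $\SR$ form a $\frac14$-interior pair. Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$, and numbers $\mu=\mu(r)$ with $1\le r\mu\le1+3r^{-4/3}$, such that the following holds for fixed $\eta$ and all large $n$. Let $G\in\RG$ with $\log^3n\le r\le\sqrt n/10$. Let $u,v$ be an $\eta$-interior pair at distance $t$, and put
\[
\sigma=t^{1/3}r^{-5/3}.
\]
\begin{enumerate}
\item[(i)] For every $x\ge0$,
\[
\Pr\Big(\lceil\mu t-x\sigma\rceil\le d_G(u,v)\le\lceil\mu t+x\sigma\rceil\Big)\ge1-Ce^{-cx^{3/2}}-n^{-10}.
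\]
\item[(ii)] For all integers $m$ and $j\ge1$,
\[
\Pr\big(m<d_G(u,v)\le m+j\big)\le C\Big(\frac{j\log^{81}t}{\sigma}+\frac1{\log^3t}\Big).
\]
\end{enumerate}
The same holds if $G$ is conditioned to have two of its vertices at $u$ and $v$.
\end{theorem}

We first show that breadth-first search in $G$ is described, up to a negligible error, by a directed optimization problem on independent Poisson layers. We then integrate by parts along translations of one layer. This gives an exact identity for two optimal costs, in which only the points where the optimal paths merge or split contribute. Each such point contributes at most $4$ on average, which leads to (i). For two paths with a common source the contribution is positive, and we show that it is rarely small, which leads to (ii).

Identities relating a variance to the displacement of an optimal path go back to Cator and Groeneboom \cite{CG} and to Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}. Gaussian integration by parts is used for the KPZ equation by Gu and Komorowski \cite{GK} and by Gu and Quastel \cite{GQ}. Those models have an explicit stationary law, whereas our proof needs none. The layered model is a relative of Bakhtin's kick-forced Burgers equation \cite{Bakhtin}, and we use shears as in \cite{Bakhtin,BCK}. Our passages between fluctuations and wandering follow the ideas of \cite{NP,Johansson}.

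\begin{remark}
(1) Taking $x=\log n$, the bounds in (i) hold a.a.s.\ for all $\eta$-interior pairs of vertices at once. The scale $\sigma$ is smaller than $tr^{-7/3}$ by a factor $(t/r)^{2/3}$.

(2) Condition on $d_G(u,v)<\infty$, so that $d_G(u,v)\le n+1$. Integrating (i) gives
\[
\E\,d_G(u,v)=\mu t+O(1+\sigma),\qquad \Var d_G(u,v)=O\big(1+t^{2/3}r^{-10/3}\big).
\]
If $\sigma\ge\log^{82}t$, then (ii) with $j$ a small multiple of $\sigma/\log^{81}t$ gives
\[
\Var d_G(u,v)=\Omega\big(t^{2/3}r^{-10/3}/\log^{162}t\big).
\]
So the fluctuations overtake the rounding error at $t\approx r^5$.

(3) The powers of the logarithm are not optimized, and we have not been able to remove them.
\end{remark}

The theorem also determines the wandering exponent.

\begin{corollary}\label{cor:paths}
In the setting of Theorem~\ref{thm:main}, suppose that $\sigma\ge\log^{84}n$. Then a.a.s., for every shortest path from $u$ to $v$, the largest distance from a vertex of the path to the line $uv$ lies between $t^{2/3}r^{-1/3}/\log^{170}n$ and $t^{2/3}r^{-1/3}\log n$.
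\end{corollary}

For the diameter we obtain a transition at $r\approx n^{1/10}$.

\begin{corollary}\label{cor:diam}
Let $G\in\RG$ with $\log^3n\le r\le\sqrt n/10$, and put $\sigma_n=n^{1/6}r^{-5/3}$.
\begin{enumerate}
\item[(i)] For every fixed $\varepsilon>0$ and every $x_n\to\infty$, a.a.s.
\[
\lceil\mu\sqrt{2n}-\varepsilon-x_n\sigma_n\rceil\le\diam(G)\le\lceil\mu\sqrt{2n}+\varepsilon+x_n\sigma_n\rceil .
\]
In particular, if $r/n^{1/10}\to\infty$, then a.a.s.\ $\diam(G)$ takes one of two consecutive values.
\item[(ii)] If $r\le n^{1/10}/\log^{50}n$, then for every sequence $m_n$, a.a.s.\ $|\diam(G)-m_n|>\sigma_n/\log^{82}n$. In particular, $\diam(G)$ is not concentrated on any bounded number of values.
\end{enumerate}
\end{corollary}

\section{Proof of Theorem~\ref{thm:main}}

Throughout, $r$ is large, $C$ and $c$ are positive absolute constants that may change from line to line, and $\|\cdot\|_p$ is the $L^p$ norm. Put
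\[
R=r^{2/3},\qquad\varrho=r^{1/4},\qquad N=\lceil\exp(r^{1/3})\rceil\ge n .
\]
Let $\cP$ be a Poisson process of intensity $1$ in the whole plane, and define $d(u,v)$ like $d_G(u,v)$, with $\cP$ in place of $V$. We shall use the Mecke formula \cite[Theorems 4.1 and 4.4]{LP}: for a Poisson process $\Pi$ of intensity $1$ and a nonnegative or integrable function $\Phi$,
\[
\E\sum_{p\in\Pi}\Phi(p,\Pi)=\int\E\,\Phi(p,\Pi\cup\{p\})\,dp,
\]
and likewise for sums over tuples of distinct points.

Call a set \emph{dense} if it comes within distance $\varrho$ of every point of $[-N^2,N^2]^2$. Since $\varrho^2/\log N\to\infty$, a union bound over a grid shows that $\cP$ is dense with probability at least $1-N^{-30}$. In the same way, with probability at least $1-n^{-20}$,
\begin{equation}\label{eq:cover}
\text{every point of $\SR$ is within distance $\varrho$ of a vertex of $G$.}
\end{equation}

\subsection{Reduction to a layered model}

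Let $K(y)=R^2-R\sqrt{R^2-y^2}$ for $|y|\le R/4$. Extend $K$ to an even $C^2$ function on $\R$ by keeping $K''$ constant for $|y|\ge R/4$. Then
\[
K(0)=K'(0)=0,\qquad1\le K''\le2 .
\]
The concave function $\kappa(Y)=r-r^{-1/3}K(r^{-1/3}Y)$ equals $\sqrt{r^2-Y^2}$ for $|Y|\le r/4$. Let $\cD$ be the closed disc of radius $r$ about the origin, and let $\cK=\{(X,Y):X\le\kappa(Y)\}$. These two convex sets coincide in the region $\{X\ge-r/2,\ |Y|\le r/4\}$. Put $\Sigma=\{X\ge0,\ |Y|\le r/8\}$.

Given sets $P_1,\dots,P_{k-1}$ and $\cC\in\{\cD,\cK\}$, a \emph{$\cC$-chain} is a sequence $p_0,\dots,p_k$ with $p_i\in P_i$ for $0<i<k$ and all steps $p_i-p_{i-1}$ in $\cC$.

\begin{lemma}\label{lem:straight}
Let $k\le N$ and $|p_0|\le N$, and let $P_1,\dots,P_{k-1}$ be dense. If $\cC=\cK$, assume that $(p_k-p_0)/k\in\Sigma$. If there is a $\cC$-chain from $p_0$ to $p_k$, then there is one whose steps are all within $Cr^{23/24}$ of $(p_k-p_0)/k$.
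\end{lemma}

\begin{proof}
We treat blocks of consecutive steps recursively, starting with the whole chain and stopping at single steps. The mean step $w$ of a block lies in $\cC$. By induction it will be within $o(r)$ of $(p_k-p_0)/k$, so $\cC$ and $\cD$ coincide within distance $r/10$ of $w$.

If $|w|\le r-2\varrho$, replace the inner points of the block by points within $\varrho$ of the equally spaced points on the segment between its ends. All steps are then within $2\varrho$ of $w$, and the block is finished.

Otherwise, split the block into two halves, as equal as possible, with mean steps $w_1,w_2\in\cC$. Each half has at least a third of the steps, so $w\pm(w_l-w)/2\in\cC$ for $l=1,2$. A segment in $\cD$ with midpoint $w$ has half-length at most $\sqrt{r^2-|w|^2}\le2\sqrt{\varrho r}$. As this is $o(r)$, the same holds in $\cC$. Hence $|w_l-w|\le4r^{5/8}$. The recursion has depth at most $\lceil\log_2N\rceil\le Cr^{1/3}$, which gives the claim.
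\end{proof}

\begin{lemma}\label{lem:transfer}
Let $u,v$ be an $\eta$-interior pair.
\begin{enumerate}
\item[(a)] If \eqref{eq:cover} holds, then some shortest path from $u$ to $v$ in $G$ has all its steps at angle $o(1)$ with $v-u$, and all its inner vertices in $Q$. The same holds for $\cP$ if $\cP$ is dense.
\item[(b)] If $A\subseteq\SR$ has area at most $n/2$, then the law of the random vertices of $G$ in $A$ has density at most $C$ with respect to the law of $\cP\cap A$.
\end{enumerate}
Consequently, $\Pr(d_G(u,v)\in J)\le C\Pr(d(u,v)\in J)+Cn^{-20}$ for every $J\subseteq\mathbb N\cup\{\infty\}$.
\end{lemma}

\begin{proof}
(a) Let $P$ be the dense set $V\cup(\R^2\setminus\SR)$, or $\cP$. Let $k$ be the least length of a $\cD$-chain from $u$ to $v$ with all $P_i=P$. Following the segment $uv$ shows that
\begin{equation}\label{eq:greedy}
t/r\le k\le\lceil t/(r-2\varrho)\rceil\le3t/r .
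\end{equation}
So the mean step has length at least $r/3$. The chain given by Lemma~\ref{lem:straight} therefore has the required angles, and its inner points lie in $Q\subseteq\SR$.

(b) Let $n'\in\{n-2,n\}$ be the number of random vertices. At a configuration of $j$ points the density is $\Pr(\mathrm{Po}(n-|A|)=n'-j)/\Pr(\mathrm{Po}(n)=n')\le C$.

The last claim follows by taking $A=Q$, whose area is at most $t^2/8\le n/2$.
\end{proof}

It thus suffices to prove Theorem~\ref{thm:main} for $d(u,v)$, with $Cn^{-20}$ in place of $n^{-10}$. We shall do so for all $r<t\le n$.

Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes of intensity $1$ on $\R\times(0,\infty)$, called \emph{layers}. A point $(y,a)$ has \emph{position} $y$ and \emph{weight} $a$. A \emph{route} from $(i,x)$ to $(j,y)$ has $\gamma_i=x$ and $\gamma_j=y$, and chooses a point $(\gamma_l,a_l)\in\Pi_l$ for each $i<l<j$. Its cost is
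\[
\sum_{i<l\le j}K(\gamma_l-\gamma_{l-1})+\sum_{i<l<j}a_l .
\]
Only finitely many routes cost less than any given number. The least cost is the \emph{passage time} $T_{i,j}(x,y)$. For fixed endpoints it is almost surely attained by a unique route, the \emph{geodesic}. Write $T_k=T_{0,k}$ and $m_k(y)=\E\,T_k(0,y)$. The model is invariant under translations and reflections of the positions, and under reversal of the order of the layers.

\begin{proposition}\label{prop:couple}
For $1\le k\le N$ and $z=(X,Y)\in k\Sigma$,
\[
\Big|\Pr\big(d(0,z)\le k\big)-\Pr\big(T_k(0,r^{-1/3}Y)\le kR^2-r^{1/3}X\big)\Big|\le N^{-20}.
\]
\end{proposition}

\begin{proof}
Let $B_i$ be the set of points of the plane that can be reached from $0$ in at most $i$ steps, and let $B_0=\emptyset$. Then $B_1=\cD$ and
\[
B_{i+1}=B_i\cup\big((\cP\cap(B_i\setminus B_{i-1}))+\cD\big).
\]
This exploration finds $B_1,\dots,B_i$ by examining $\cP$ only in $B_{i-1}$. Its law is therefore unchanged if step $i$ uses an independent copy $\cP_i$ of $\cP$. We make this change, and assume that $\cP_1,\dots,\cP_N$ are dense, which fails with probability at most $N^{-20}$.

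Let $B'_{i+1}=(\cP_i\cap B_i)+\cD$. We show by induction that $B_{i+1}=B'_{i+1}$ for $1\le i<k$. Since $B_i$ is a union of discs of radius $r$, each of its points is within $2\varrho$ of $\cP_i\cap B_i$. So $B'_{i+1}$ contains the $(r-2\varrho)$-neighbourhood of $B_i$, and $B_{i+1}\subseteq B'_{i+1}$. For the converse, it suffices to consider a point $z'\notin B_i$ within distance $r$ of some $p\in B_{i-1}$. Take $q\in\cP_i$ within $\varrho$ of the midpoint of $pz'$. By induction, $B_i$ contains the $(r-2\varrho)$-neighbourhood of $B_{i-1}$. As $q$ is within $r/2+\varrho$ of both $p$ and $z'$, it lies in $B_i\setminus B_{i-1}$. Hence $z'\in B_{i+1}$.

Thus $z\in B_k$ if and only if there is a $\cD$-chain from $0$ to $z$ through $\cP_1,\dots,\cP_{k-1}$. By Lemma~\ref{lem:straight}, this holds if and only if there is such a $\cK$-chain.

We now compute the probability of the latter event, without assuming density. The set reached by $\cK$-chains with $i$ steps has the form $\{X\le\kappa_i(Y)\}$, where $\kappa_1=\kappa$ and
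\[
\kappa_{i+1}(Y)=\max\{X'+\kappa(Y-Y'):(X',Y')\in\cP_i,\ X'\le\kappa_i(Y')\}.
\]
The map $(X',Y')\mapsto(r^{-1/3}Y',\,r^{1/3}(\kappa_i(Y')-X'))$ preserves area and depends only on $\cP_1,\dots,\cP_{i-1}$. It therefore sends the points in this maximum to a layer $\Pi_i$ that is independent of the past. The recursion now says that $r^{1/3}(ir-\kappa_i(r^{1/3}y))=T_i(0,y)$ for all $i$ and $y$.
\end{proof}

We record three elementary properties of the layered model.

\smallskip
\emph{Straight routes.} If $\Delta_1,\dots,\Delta_k$ have mean $w$, then
\begin{equation}\label{eq:taylor}
\tfrac12\sum(\Delta_i-w)^2\le\sum K(\Delta_i)-kK(w)\le\sum(\Delta_i-w)^2 .
\end{equation}
Choosing in each layer the lightest point within $\nu/2$ of the straight line gives
\begin{equation}\label{eq:crude}
0\le T_k(0,y)-kK(y/k)\le k\nu^2+S/\nu,\qquad\Pr(S\ge z)\le2^ke^{-z/2},
\end{equation}
where $S$ is a sum of $k-1$ independent exponential variables of mean $1$. With $\nu=(1+p/k)^{1/3}$ this yields
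\begin{equation}\label{eq:crudep}
\|T_k(0,y)-m_k(y)\|_p\le Ck^{1/3}(k+p)^{2/3}\qquad(p\ge2).
\end{equation}
In particular, passage times, and the steps and weights of geodesics, have moments of all orders. These moments are polynomial in $k$ when the endpoints are $O(k)$.

\smallskip
\emph{Order.} Since $K$ is convex, replacing two routes by their layerwise leftmost and rightmost routes does not increase their total cost. So geodesics with ordered endpoints are ordered, and
\begin{equation}\label{eq:order}
x\mapsto T_{i,j}(x,y)-T_{i,j}(x,y')\quad\text{is nondecreasing whenever $y\le y'$.}
\end{equation}

\smallskip
\emph{Shears.} Let $H=T_k(x,y)$ have geodesic $\pi$. For $0<i<k$ and $\phi=(\phi_0,\dots,\phi_k)$ with $\phi_0=0$, put
\begin{gather*}
X_iH=K'(\pi_i-\pi_{i-1})-K'(\pi_{i+1}-\pi_i),\qquad\cE(\phi)=\sum_{i=1}^k(\phi_i-\phi_{i-1})^2,\\
X_\phi H=\sum_{i=1}^k(\phi_i-\phi_{i-1})K'(\pi_i-\pi_{i-1})=\sum_{i=1}^{k-1}\phi_iX_iH+\phi_kK'(\pi_k-\pi_{k-1}).
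\end{gather*}
Translate each layer $i$ by $\theta\phi_i$, and the final endpoint by $\theta\phi_k$. The new passage time $H^\theta$ has the law of $T_k(x,y+\theta\phi_k)$. Using the translate of $\pi$ gives $H^\theta\le H+\theta X_\phi H+\theta^2\cE(\phi)$. Hence
\begin{equation}\label{eq:shear}
|X_\phi H|\le\theta^{-1}\max_\pm|H-H^{\pm\theta}|+\theta\cE(\phi)\qquad(\theta>0).
\end{equation}
Taking $\phi_i=i/k$ and expectations in the bound on $H^\theta$ also shows that
\begin{equation}\label{eq:concave}
y\mapsto m_k(y)-y^2/k\quad\text{is concave and even.}
\end{equation}
The rotation invariance of $\cP$ gives the opposite bound on the curvature.

\begin{lemma}\label{lem:curv}
If $k\le N$ and $|y|+|s|\le kR/8$, then $m_k(y+s)+m_k(y-s)-2m_k(y)\ge s^2/k-4$.
\end{lemma}

\begin{proof}
Let $Z=\max\{kR^2-T_k(0,0),\,kR^2/2\}$. By \eqref{eq:crude}, $Z=kR^2-T_k(0,0)$ with probability at least $1-N^{-20}$. Let $|y|\le kR/8$ and $0\le b\le kR^2$. Apply Proposition~\ref{prop:couple} to $z=r^{-1/3}(kR^2-b,Ry)$ and to $(|z|,0)$. Their distances from $0$ have the same law, so
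\[
\big|\Pr(T_k(0,y)\le b)-\Pr\big(kR^2-\sqrt{Z^2-R^2y^2}\le b\big)\big|\le3N^{-20}.
\]
Integrate over $b$, and note that $\E(T_k(0,y)-kR^2)_+=o(1)$ by \eqref{eq:crude}. It follows that $m_k(y)$ is within $1$ of $kR^2-\E\sqrt{Z^2-R^2y^2}$. This function of $y$ has second derivative at least $\E(R^2/Z)\ge1/k$.
\end{proof}

\subsection{An integration by parts formula}

Let $F$ and $H$ be passage times from layer $0$ to layer $k$, with deterministic endpoints and geodesics $\gamma$ and $\pi$. For $0<i<k$ define
\[
W_i=\begin{cases}a\,(X_iF-X_iH)&\text{if $\gamma$ and $\pi$ use the same point $(y,a)$ of $\Pi_i$,}\\0&\text{otherwise.}\end{cases}
\]
By uniqueness, the geodesics agree between any two common points. So \emph{at most two of the $W_i$ are nonzero}, and at most one is nonzero if the starting points coincide. Let $\E_i$ denote expectation over $\Pi_i$, with all other layers fixed.

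\begin{lemma}\label{lem:ibp}
Let $\Psi\in C^1(\R^2)$ and its gradient have polynomial growth, and let $\psi\ge0$ be measurable. Then
\begin{align}
\E_i[\Psi(F,H)\,X_iH]&=\E_i[\partial_1\Psi(F,H)\,W_i],\label{eq:ibp}\\
\E_i[\psi(H-F)\,|W_i|]&\le4\,\E_i[\psi(H-F)\,\one_{W_i\ne0}].\label{eq:four}
\end{align}
\end{lemma}

\begin{proof}
If $F=T_k(x_0,x_1)$, put $f(y)=T_{0,i}(x_0,y)+T_{i,k}(y,x_1)$. Define $h$ from $H$ in the same way, and let $D=f-h$. These functions do not depend on $\Pi_i$, and
\[
F=\min_{(y,a)\in\Pi_i}(f(y)+a),\qquad H=\min_{(y,a)\in\Pi_i}(h(y)+a).
\]
Both $f$ and $h$ tend to infinity with $|y|$. Since $K''\le2$, the functions $f(y)-2y^2$ and $h(y)-2y^2$ are concave. So $f$ and $h$ are locally Lipschitz, and almost surely differentiable at all positions of $\Pi_i$. Moreover $X_iF=f'(\gamma_i)$ and $X_iH=h'(\pi_i)$.

Add a point $(y,a)$ to $\Pi_i$, and write $z=h(y)+a$. Ignoring ties, the new geodesic $\pi$ uses this point exactly when $z<H$. The new passage times are then $\xi(y,z)=(\min\{F,z+D(y)\},z)$, and the new $\gamma$ also uses the point exactly when $z+D(y)<F$. Define
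\[
U(y)=\int_{h(y)<z<H}(z-h(y))\,\Psi(\xi(y,z))\,dz .
\]
This function is Lipschitz and has compact support, so $\int U'(y)\,dy=0$. Written out, this says
\[
\iint_{h(y)<z<H}h'(y)\,\Psi(\xi)\,dz\,dy=\iint_{h(y)<z<H}(z-h(y))\,D'(y)\,\partial_1\Psi(\xi)\,\one_{z+D(y)<F}\,dz\,dy .
\]
By the Mecke formula, the expectations of the two sides are the two sides of \eqref{eq:ibp}.

For \eqref{eq:four}, the Mecke formula shows that a common point of $\gamma$ and $\pi$ in layer $i$ has density $e^{-A(y,a)}\,dy\,da$, where
\[
A(y,a)=\int\max\{0,\ f(y)+a-f(x),\ h(y)+a-h(x)\}\,dx
\]
is the area that must contain no other point. We have $f(x)\le f(y)+f'(y)(x-y)+2(x-y)^2$, so $f\le f(y)$ on an interval of length $|f'(y)|/2$. The same is true of $h$. One of these two intervals has length at least $\lambda=|D'(y)|/4$, so $A(y,a)-\lambda a$ is nondecreasing in $a$. If $\lambda>0$, the conditional mean of the weight $a$ given the position $y$ is therefore at most $1/\lambda$. Finally, $|W_i|=4\lambda a$, while $H-F=-D(y)$ does not depend on $a$.
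\end{proof}

A passage time is a locally Lipschitz function of its endpoints. When the geodesic is unique, its derivatives are obtained by differentiating the cost of that geodesic. By Fubini's theorem and the moment bounds above, we may therefore differentiate its moments under the expectation.

\subsection{Proof of statement (i)}

\begin{proposition}\label{prop:conc}
For $k\le N$, $|y|\le kR/16$ and $p\ge2$, we have $\|T_k(0,y)-m_k(y)\|_p\le Cp^{2/3}k^{1/3}$.
\end{proposition}

\begin{proof}
By \eqref{eq:crudep} we may assume that $p\le k$. Put
\[
M(\theta)=p^{2/3}k^{1/3}+\sup_{|y|\le\theta k}\|T_k(0,y)-m_k(y)\|_p ,
\]
so that $p\le M(\theta)\le Ck$. Let $\theta+4\le R/8$ and $|y|\le\theta k$. Take $F=T_k(0,y)$ and $H_s=T_k(s,y+s)$ for $s\ge0$, and put $Y_s=H_s-F$. Let $\mathcal M_s$ be the event that the two geodesics share a point. Since $\partial_sH_s=-\sum_iX_iH_s$, Lemma~\ref{lem:ibp} gives
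\[
\frac d{ds}\E|Y_s|^p=p(p-1)\sum_i\E\big[|Y_s|^{p-2}W_i\big]\le8p^2\,\E\big[|Y_s|^{p-2}\one_{\mathcal M_s}\big].
\]
By H\"older's inequality, $\frac d{ds}\|Y_s\|_p^2\le16p\Pr(\mathcal M_s)^{2/p}$. The layers are ergodic under simultaneous translation, so $s^{-1}\int_0^sY_{s'}\,ds'\to\E F-F$ in $L^p$ as $s\to\infty$. Therefore
\begin{equation}\label{eq:meet}
\|F-\E F\|_p^2\le16p\int_0^\infty\Pr(\mathcal M_s)^{2/p}\,ds .
\end{equation}

On $\mathcal M_s$ we can exchange the two geodesics at a common point, and so
\[
T_k(0,y+s)+T_k(s,y)-F-H_s\le0 .
\]
For $s\le4k$, the left side has mean at least $s^2/k-4$ by Lemma~\ref{lem:curv}. Markov's inequality then gives
\[
\Pr(\mathcal M_s)^{1/p}\le\min\{1,\ 8kM(\theta+4)/s^2\}.
\]
For $s>4k$, we use instead that the first two terms add up to at least $2kK(y/k)+s^2/k$. So $F$ or $H_s$ exceeds $kK(y/k)$ by at least $s^2/(2k)$, and \eqref{eq:crude} with $\nu=1$ gives $\Pr(\mathcal M_s)\le2e^{-s^2/(8k)}$. The integral in \eqref{eq:meet} is thus at most $C\sqrt{kM(\theta+4)}$.

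In terms of $\omega(\theta)=M(\theta)/(p^{2/3}k^{1/3})\in[1,Ck]$, we have proved that $\omega(\theta)\le C\omega(\theta+4)^{1/4}$. Iterating $j=\lfloor R/64\rfloor$ times gives $\omega(R/16)\le C(Ck)^{4^{-j}}$. This is bounded, because $\log k\le2\sqrt R$.
\end{proof}

Put $\beta=m_N(0)/N$. This number depends only on $r$, and $0\le\beta\le2$ by \eqref{eq:crude}.

\begin{proposition}\label{prop:mean}
For $k\le N$, we have $|m_k(0)-\beta k|\le Ck^{1/3}$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:line}
\E\min_yT_k(0,y)\ge m_k(0)-Ck^{1/3}.
\end{equation}
For $|y|\ge3k$ we have $T_k(0,y)\ge y^2/(2k)>m_k(0)$. By symmetry it is enough to consider the intervals $I_j=[(j-1)k^{2/3},jk^{2/3}]$ with $1\le j\le4k^{1/3}$.

Let $y_0\le y$ be points of $I_j$. Take $F=T_k(0,y_0)$, $H=T_k(0,y)$, $Y=H-F$ and $\phi_i=i/k$. By \eqref{eq:concave} and Lemma~\ref{lem:curv}, $|m_k(z)-m_k(0)|\le Cj^2k^{1/3}$ for $|z|\le2jk^{2/3}$. So Proposition~\ref{prop:conc} and \eqref{eq:shear} with $\theta=jk^{2/3}$ give $\|X_\phi H\|_4\le Cjk^{-1/3}$. Since $\partial_yH=X_\phi H-\sum_i\phi_iX_iH$, Lemma~\ref{lem:ibp} gives
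\[
\frac d{dy}\E Y^4=4\,\E[Y^3X_\phi H]+12\sum_i\phi_i\,\E[Y^2W_i]\le Cjk^{-1/3}\|Y\|_4^3+C\|Y\|_4^2 .
\]
Hence $\frac d{dy}\|Y\|_4^2\le C+Cjk^{-1/3}\|Y\|_4$. As $y-y_0\le k^{2/3}$, we obtain $\|Y\|_4\le Cj\sqrt{y-y_0}$.

Summing the largest increments over the dyadic subdivisions of $I_j$, we see that the oscillation of $T_k(0,\cdot)$ on $I_j$ has $L^4$ norm at most $\sum_{l\ge0}2^{l/4}\,Cj\,(2^{-l}k^{2/3})^{1/2}\le Cjk^{1/3}$. Applying Proposition~\ref{prop:conc} and Lemma~\ref{lem:curv} at the left end of $I_j$, we get
\[
m_k(0)-\min_{y\in I_j}T_k(0,y)\le Z_j-\tfrac12(j-1)^2k^{1/3},\qquad\text{where }\|Z_j\|_4\le Cjk^{1/3}.
\]
Since $(z-b)_+\le z^4/b^3$ for $b>0$, the positive part of the right side has mean at most $Ck^{1/3}/j^2$. Summing over $j$ proves \eqref{eq:line}.

Let $e_k=m_k(0)-\beta k$ and $i+j\le N$. Cutting a geodesic at layer $i$ and using \eqref{eq:line} gives $e_{i+j}\ge e_i+e_j-C(i+j)^{1/3}$. Passing through the lightest point of layer $i$ with position in $[-\frac12,\frac12]$ and using \eqref{eq:concave} gives $e_{i+j}\le e_i+e_j+2$.

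Let $e^*=\max_{k\le N}|e_k|$, and recall that $e_N=0$. For $k\le N/2$ we get $|e_k|\le e^*/2+CN^{1/3}$. For $N/2<k<N$ we get $|e_k|\le|e_{N-k}|+CN^{1/3}$. Hence $e^*\le CN^{1/3}$. To finish, iterate the inequality $|e_k|/k\le|e_{2k}|/(2k)+Ck^{-2/3}$ until the index exceeds $N/2$.
\end{proof}

The two propositions and Markov's inequality give
\begin{equation}\label{eq:tail}
\Pr\big(|T_k(0,0)-\beta k|\ge xk^{1/3}\big)\le Ce^{-cx^{3/2}}\qquad(k\le N,\ x\ge0).
\end{equation}
Define $\mu=1/(r-\beta r^{-1/3})$, so that $1\le r\mu\le1+3r^{-4/3}$. For points $u,v$ at distance $t$, Proposition~\ref{prop:couple} reads
\begin{equation}\label{eq:law}
\Pr(d(u,v)\le k)=\Pr\big(T_k(0,0)-\beta k\le(R^2-\beta)(k-\mu t)\big)+O(N^{-20}).
\end{equation}
By \eqref{eq:greedy} we need only consider $1\le k\le3t/r$, and then $(R^2-\beta)\sigma\ge k^{1/3}/2$. Statement (i) follows from \eqref{eq:tail} and \eqref{eq:law} with $k=\lceil\mu t+x\sigma\rceil$ and with $k=\lceil\mu t-x\sigma\rceil-1$.

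\subsection{Proof of statement (ii)}

We prove the following estimate for the layered model.

\begin{proposition}\label{prop:anti}
For $2\le k\le N$ and every interval $I$,
\[
\Pr(T_k(0,0)\in I)\le C\big(|I|\,k^{-1/3}\log^{75}k+\log^{-3}k\big).
\]
\end{proposition}

We may assume that $k$ is large. Put
\[
\ell=\log k,\qquad L=\ell^3,\qquad q=\lceil\ell^2\rceil,\qquad s=k^{2/3}L^{-14}.
\]
From now on $F=T_k(0,0)$ and $H=T_k(0,s)$. Their geodesics $\gamma$ and $\pi$ agree up to some layer $\tau\in\{0,\dots,k-1\}$, and $\gamma_i<\pi_i$ for $i>\tau$. Let $a_i$ and $b_i$ be their respective weights, and put $\delta=\pi_{\tau+1}-\gamma_{\tau+1}$. Write $W=\sum_iW_i$. If $\tau=0$ then $W=0$, and otherwise
\begin{equation}\label{eq:W}
W=W_\tau=a_\tau\big(K'(\pi_{\tau+1}-\gamma_\tau)-K'(\gamma_{\tau+1}-\gamma_\tau)\big)\ge a_\tau\delta>0 .
\end{equation}
By \eqref{eq:four}, $\E W\le4$. If $\phi_0=\phi_k=0$, then summing \eqref{eq:ibp} over the layers gives
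\begin{equation}\label{eq:key}
\E[\partial_1\Psi(F,H)\,W\phi_\tau]=\E[\Psi(F,H)\,X_\phi H].
\end{equation}
For such $\phi$, Proposition~\ref{prop:conc} and \eqref{eq:shear} with $\theta=k^{1/6}\cE(\phi)^{-1/2}$ give
\begin{equation}\label{eq:force}
\|X_\phi H\|_p\le Cp^{2/3}k^{1/6}\cE(\phi)^{1/2}.
\end{equation}

To use \eqref{eq:key}, we must show that $W$ is not too small and that $\tau$ is not too close to $0$ or $k$. We say that an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(k^{-B})$ for every fixed $B$, uniformly in $r$.

Let $\mathcal A$ be the event that the following two properties hold in the layers $1,\dots,k-1$.
\begin{enumerate}
\item[(A1)] In each layer, every unit interval in $[-k^2,k^2]$ contains the position of a point of weight at most $\ell^2$.
\item[(A2)] Any $q$ points in consecutive layers, with positions in $[-k^2,k^2]$ and steps of size at most $L$, have total weight at least $q/(20L)$.
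\end{enumerate}

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(a)] The event $\mathcal A$ holds w.o.p.
\item[(b)] If \textup{(A1)} holds, even with $\ell^2+1$ in place of $\ell^2$, then all steps of optimal routes from $(0,0)$ to $(k,0)$ or $(k,s)$ have size at most $L$.
\item[(c)] W.o.p., for all $0<j<k$,
\[
|\gamma_j|,|\pi_j|\le Lk^{1/6}\sqrt j\qquad\text{and}\qquad|\gamma_j|,|\pi_j-s|\le Lk^{1/6}\sqrt{k-j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Property (A1) fails with probability at most $Ck^3e^{-\ell^2/2}$. The expected number of sequences violating (A2) is at most $2k^3(2L)^q(q/(20L))^q/q!\le2k^3(e/10)^q$.

(b) Halve the route repeatedly, as in Lemma~\ref{lem:straight}. Suppose that a block of $j$ steps has mean step $w$, and that one of its halves has mean step $w'$. By \eqref{eq:taylor}, the block costs at least $jK(w)+j(w'-w)^2/6$. By (A1), it can be replaced at cost at most $jK(w)+j(\ell^2+2)$. So $|w'-w|\le3\ell$. There are at most $2\ell$ levels, so all mean steps have size at most $1+6\ell^2\le L$. The same induction keeps the ends of all blocks in $[-kL,kL]$, where (A1) applies.

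(c) We claim that w.o.p., for all $j<k$ and all real $y$,
\[
T_j(0,y)\ge\beta j+y^2/(4j)-\ell^2k^{1/3}.
\]
For $|y|\ge3j$ this follows from $T_j(0,y)\ge y^2/(2j)$. For integers $|y|\le3j$ it follows, with $2\ell$ in place of $\ell^2$, from Lemma~\ref{lem:curv}, Propositions~\ref{prop:conc} and~\ref{prop:mean}, and a union bound. Between consecutive integers we lose at most $1/4$, because $T_j(0,y)-y^2/(4j)-y^2$ is concave. This proves the claim.

The corresponding bound holds for $T_{j,k}(y,s)$. Also, w.o.p.\ $H\le\beta k+\ell^2k^{1/3}$, by \eqref{eq:concave} and the same two propositions. Hence
\[
\frac{\pi_j^2}{4j}+\frac{(\pi_j-s)^2}{4(k-j)}\le3\ell^2k^{1/3}.
\]
The argument for $\gamma$ is the same.
\end{proof}

The layer $\tau$ is selected by the geodesics, so estimates for a typical layer do not apply to it. We handle it by modifications of the environment that keep track of the branching.

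\begin{lemma}\label{lem:weight}
With probability at least $1-C/L$, we have $\tau\ge1$ and $W\ge L^{-10}$.
\end{lemma}

\begin{proof}
Put $\alpha=L^{-3}$ and $\epsilon=L^{-7}$.

\smallskip
\emph{Step 1: the weights at the branching are not small.} Let $a^*$ be one of $a_\tau$, $a_{\tau+1}$ and $b_{\tau+1}$, and let $i\in\{\tau,\tau+1\}$ be its layer. Events involving $a^*$ are understood to require $0<i<k$. We claim that
\begin{equation}\label{eq:light}
\Pr(\mathcal A,\ a^*\le\alpha)\le C/L .
\end{equation}
Given $0\le\theta\le L^{-2}$, modify the environment in two ways. First, multiply by $1-1/q$ the weights of the points of $\gamma$ in the layers $\max\{1,i-q\},\dots,i-1$. These points also belong to $\pi$. Let $g$ be the total decrease. Second, add $\theta$ to the weight of every point of layer $i$ whose position is in the window $[\gamma_{i-1}-L^2,\gamma_{i-1}+L^2]$.

On $\mathcal A$, the routes $\gamma$ and $\pi$ remain the geodesics. Indeed, their costs change by $\theta-g$. The cost of any other route through the window changes by at least $\theta-g$, so it does not become optimal. Suppose that a new optimal route avoids the window. Its steps have size at most $L$ by Lemma~\ref{lem:reg}(b), and $2qL\le L^2$. So it does not meet $\gamma$ in the layers $\max\{0,i-q\},\dots,i-1$. Hence $i>q$, and the cost of this route is unchanged. But then $g\ge1/(20L)>\theta$ by (A2), which contradicts its optimality.

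We now compare probabilities. For each value of $\tau$, the Mecke formula writes the probability of an event as a Lebesgue integral over the points of $\gamma\cup\pi$, followed by an expectation over the remaining Poisson points. On the first set of variables, our modification is an injective affine map that fixes positions and has Jacobian at least $(1-1/q)^q\ge1/4$. It sends the remaining points to a Poisson process conditioned to avoid a rectangle of area $2L^2\theta\le2$. This law has density at most $e^2$ with respect to the original one. Therefore
\[
\Pr(\mathcal A,\ a^*\le\alpha)\le4e^2\Pr(\theta<a^*\le\theta+\alpha).
\]
Averaging over $\theta\in[0,L^{-2}]$ gives the bound $4e^2\alpha L^2$, which proves \eqref{eq:light}.

\smallskip
\emph{Step 2: the opening is not small.} For $0<i<k$, let $\mathcal B_i$ be the event that $\mathcal A$ holds, $\tau=i-1$, $\delta\le\epsilon$ and $a_i,b_i\ge\alpha$. Let $f$, $h$ and $D=f-h$ be as in the proof of Lemma~\ref{lem:ibp}. The starting points agree, so $D$ is nondecreasing by \eqref{eq:order}. Put $\Lambda_i=D(\gamma_i+\epsilon)-D(\gamma_i)$, and let $\mathcal C_i$ be the event that
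\[
f(y)+\alpha/2<F\quad\text{and}\quad h(y)+\alpha/2<H\qquad\text{for all }y\in[\gamma_i,\gamma_i+\epsilon].
\]
On $\mathcal C_i$, any point added to layer $i$ in $[\gamma_i,\gamma_i+\epsilon]\times(0,\alpha/2]$ lies on both new geodesics. The Mecke formula therefore gives
\[
\E W_i\ge\frac{\alpha^2}8\,\E[\Lambda_i\one_{\mathcal C_i}].
\]

On $\mathcal B_i$ we have $|f'(\gamma_i)|,|h'(\pi_i)|\le4L$. So $f\le f(\gamma_i)+5L\epsilon$ and $h\le h(\pi_i)+5L\epsilon$ on $[\gamma_i,\gamma_i+\epsilon]$, and $\mathcal C_i$ holds. Now delete the point $(\pi_i,b_i)$. This leaves $\gamma$ and $F$ unchanged and can only increase $H$, so $\mathcal C_i$ still holds. By optimality of $\gamma$ and $\pi$, the deleted point satisfies
\[
f(\gamma_i)+a_i-f(\pi_i)\le b_i\le h(\gamma_i)+a_i-h(\pi_i).
\]
This interval has length $D(\pi_i)-D(\gamma_i)\le\Lambda_i$. So, given the remaining points, the deleted one lies in a set of area at most $\epsilon\Lambda_i$. The Mecke formula gives $\Pr(\mathcal B_i)\le\epsilon\,\E[\Lambda_i\one_{\mathcal C_i}]$. Hence
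\[
\sum_i\Pr(\mathcal B_i)\le8\epsilon\alpha^{-2}\,\E W\le32/L .
\]
If $\tau=k-1$ then $\delta=s>\epsilon$. Together with Step 1, this shows that $\Pr(\delta\le\epsilon)\le C/L$.

\smallskip
\emph{Step 3: the branching is not at the source.} Moving the starting point of $\pi$ to $-x$ gives $m_k(s+x)\le m_k(s)+x\,\E K'(\pi_1)+x^2$. Thus $\E K'(\pi_1)-2s/k$ is a supergradient at $s$ of the concave function in \eqref{eq:concave}. Likewise $\E K'(\gamma_1)$ is a supergradient at $0$. Hence
\[
\E(\pi_1-\gamma_1)\le\E\big[K'(\pi_1)-K'(\gamma_1)\big]\le2s/k,
\]
and $\Pr(\tau=0,\ \delta>\epsilon)\le2s/(k\epsilon)\le1/L$. The lemma now follows from \eqref{eq:W}.
\end{proof}

\begin{lemma}\label{lem:time}
Let $\rho=kL^{-30}/4$. With probability at least $1-C/L$, we have $k/8<\tau\le k-\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reg}(c), w.o.p.\ $s\le2Lk^{1/6}\sqrt{k-\tau}$. This is the upper bound on $\tau$.

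For the lower bound, let $j\le k/8$ be a power of $2$. Let $\phi$ rise linearly from $0$ to $1$ on $[0,j]$, equal $1$ on $[j,2j]$, fall linearly to $0$ on $[2j,3j]$, and vanish afterwards. Then $\cE(\phi)=2/j$, so \eqref{eq:force} shows that w.o.p.\ $|X_\phi H|\le Lk^{1/6}j^{-1/2}$.

The function $D(y)=T_{3j,k}(y,0)-T_{3j,k}(y,s)$ is nondecreasing, and depends only on the layers after $3j$. Applying \eqref{eq:ibp} with $\Psi=1$ in the earlier layers gives $\E[D(0)X_\phi H]=0$. So \eqref{eq:key} with $\Psi=F-H$ becomes
\[
\E[W\phi_\tau]=\E\big[(F-H-D(0))\,X_\phi H\big].
\]
Following one geodesic up to layer $3j$ and then heading for the other target shows that $D(\gamma_{3j})\le F-H\le D(\pi_{3j})$. With $x=Lk^{1/6}\sqrt{3j}$, Lemma~\ref{lem:reg}(c) therefore gives w.o.p.
\[
|F-H-D(0)|\le D(x)-D(-x).
\]
By \eqref{eq:concave}, $\E[D(x)-D(-x)]=m_{k-3j}(s+x)-m_{k-3j}(s-x)\le8sx/k$. The exceptional events contribute at most $1/k$, by the Cauchy--Schwarz inequality and the polynomial moment bounds. Hence
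\[
\E[W\one_{j\le\tau\le2j}]\le CL^2sk^{-2/3}+1/k\le CL^{-12}.
\]
There are fewer than $L$ values of $j$, so $\Pr(1\le\tau\le k/8,\ W\ge L^{-10})\le C/L$. Now apply Lemma~\ref{lem:weight}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
We may assume that $0<|I|<\infty$. Choose a smooth nondecreasing function $\chi$ with bounded derivative, such that $0\le\chi\le2|I|$ and $\chi'\ge1$ on $I$. Let $\phi_i=\min\{1,\,i/\rho,\,(k-i)/\rho\}$, so that $\cE(\phi)\le2/\rho$. By \eqref{eq:key} with $\Psi=\chi(F)$, and by \eqref{eq:force},
\[
\E[\one_{F\in I}\,W\phi_\tau]\le2|I|\,\E|X_\phi H|\le C|I|L^{15}k^{-1/3}.
\]
By Lemmas~\ref{lem:weight} and~\ref{lem:time}, $W\phi_\tau\ge L^{-10}$ with probability at least $1-C/L$. Hence $\Pr(F\in I)\le C|I|L^{25}k^{-1/3}+C/L$.
\end{proof}

We can now prove statement (ii). We may assume that $j\le\sigma$, and hence that $t\ge r^5$. By \eqref{eq:greedy} we may also assume that $k:=m$ lies in $[t/(2r),3t/r]$. Then $j<k/2$, $\log k=\Theta(\log t)$ and $k^{1/3}=\Theta(R^2\sigma)$.

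Apply Lemma~\ref{lem:reg} with $k+j$ in place of $k$. W.o.p.\ the geodesic of $T_{k+j}(0,0)$ is within $4jL$ of $0$ in layer $k-j$. Continuing from there to $(k,0)$ along a nearly straight route, by (A1), gives $T_k(0,0)\le T_{k+j}(0,0)+CjL^2$. Now subtract \eqref{eq:law} for $k$ from \eqref{eq:law} for $k+j$. We obtain
\[
\Pr(k<d(u,v)\le k+j)\le\Pr(T_k(0,0)\in I)+C/k,
\]
where $I$ is an interval of length at most $jR^2+CjL^2\le CjR^2L^2$. Proposition~\ref{prop:anti} bounds the right side by $CjL^{27}/\sigma+C/L$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:paths}]
Since $t/r\to\infty$, \eqref{eq:greedy} shows that a.a.s.\ all shortest paths lie in a deterministic ellipse with foci $u,v$ and area $o(n)$. Let $A$ be the union of $Q$ and the part of this ellipse in $\SR$. By Lemma~\ref{lem:transfer}(a), a.a.s.\ every shortest path through $\cP\cap A$ is also a shortest path through $\cP$. So by Lemma~\ref{lem:transfer}(b) it suffices to treat $\cP$.

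Take $u=(0,0)$ and $v=(t,0)$. Put $\lambda=\log n$, $M=\lceil\lambda\rceil$ and $w=\lambda^{-170}\sqrt{tr\sigma}$, and note that $\sqrt{tr\sigma}=t^{2/3}r^{-1/3}$. Let $u_i=(0,3iw)$ and $v_i=(t,3iw)$ for $0\le i\le M$. By statement (i) for $d$ and the Mecke formula, a.a.s.
\begin{equation}\label{eq:all}
\big|d(p,z)-\mu|p-z|\big|\le1+\lambda|p-z|^{1/3}r^{-5/3}
\end{equation}
for all $p\in\{u_i,v_i:0\le i\le M\}$ and all $z\in\cP\cup\{v\}$ with $0<|p-z|\le3t$. So every vertex $z$ of a shortest path satisfies $|z-u|+|z-v|\le t+Cr\sigma\lambda$. This gives the upper bound.

For the lower bound, let $d_i$ be the least length of a path from $u_i$ to $v_i$ inside the strip $|Y-3iw|\le w$. The $d_i$ are independent and identically distributed. Put $t'=t\lambda^{-252}\ge r^5$. On a path attaining $d_i$, let $z$ be the first vertex with $X\ge t'$. Then $|z-u|\le|z-u_i|+(4Mw)^2/t'$, so \eqref{eq:all} gives $d(u,z)\le d(u_i,z)+C\sigma\lambda^{-83}$. Doing the same at the other end, we find that a.a.s.
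\[
d(u,v)\le\min_id_i+C\sigma\lambda^{-83}.
\]
We must show that $\Pr(d(u,v)=d_0)\to0$. Let $m$ be the least integer with $\Pr(d_0\le m)\ge M^{-1/2}$. If there is none, we are done. Otherwise $\min_id_i\le m$ a.a.s., and so
\[
\Pr(d(u,v)=d_0)\le\Pr(d_0<m)+\Pr\big(m\le d(u,v)\le m+C\sigma\lambda^{-83}\big)+o(1).
\]
This tends to $0$ by the choice of $m$ and statement (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
Fix $0<\varepsilon<1/10$. Extend each diagonal of $\SR$ by $\varepsilon r$ at both ends, and let $D_1$ and $D_2$ be the graph distances between the ends of the two extended diagonals. Let $D_0$ be the graph distance between the ends of one diagonal shortened by $\varepsilon r$ at both ends. All three pairs are $\frac14$-interior. We show that \eqref{eq:cover} implies
\begin{equation}\label{eq:sandwich}
\max\{D_0,\ D_1-2,\ D_2-2\}\le\diam(G)\le\max\{D_1,D_2\}.
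\end{equation}
Since $\varepsilon$ is arbitrary, both statements then follow from Theorem~\ref{thm:main} applied to $D_0$, $D_1$ and $D_2$.

We use the following comparison. Let $p,p'$ be a $\frac14$-interior pair with $|p-p'|\ge\sqrt n$. Let $y,y'\in\SR$ be such that $|y-p|$ and $|y'-p'|$ lie in $[\varepsilon r/2,\sqrt n/10]$, and the angles $\angle ypp'$ and $\angle y'p'p$ are at most $\pi/4$. We claim that $d_G(y,y')\le d_G(p,p')$.

Take the shortest path from $p$ to $p'$ given by Lemma~\ref{lem:transfer}(a). Put $b=|y-p|$, and let $z$ be the first vertex of the path with $\zeta:=|z-p|\ge2b$. Then $\zeta\le2b+r\le(2+2/\varepsilon)b$ and $\angle ypz\le\pi/3$. By the cosine rule,
\[
|z-y|\le\zeta-b/4\le(1-2\varrho/r)\,\zeta .
\]
Following the segment $yz$, as in \eqref{eq:greedy}, gives $d_G(y,z)\le\lceil\zeta/r\rceil\le d_G(p,z)$. The same argument applies at the other end, and the two replaced pieces are disjoint because $\zeta\le0.3\sqrt n$. This proves the claim.

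Applied with $p,p'$ the ends of an extended diagonal, the claim gives the upper bound in \eqref{eq:sandwich} for pairs of vertices within $\sqrt n/20$ of opposite corners. Any other pair is at Euclidean distance at most $(1-c)\sqrt{2n}$, and hence at graph distance at most $\lceil\sqrt{2n}/r\rceil\le D_1$.

For the lower bound, choose a vertex within $\varrho$ of each corner. These vertices are within $r$ of the ends of the extended diagonals, so $\diam(G)\ge\max\{D_1,D_2\}-2$. Finally, apply the claim with $p,p'$ two opposite ones among these vertices, and $y,y'$ the ends of the shortened diagonal. This gives $\diam(G)\ge D_0$.
\end{proof}

\section{Open problems}

Theorem~\ref{thm:main} determines the variance of $d_G(u,v)$ only up to a power of $\log t$. We expect the upper bound to be sharp when $t/r^5\to\infty$. The main obstacle is Lemma~\ref{lem:weight}: one would need to show that $W$ is of order $1$ with probability bounded away from $0$.

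We have not identified a limit law. KPZ universality suggests that, when $t/r^5\to\infty$, the variable $(\mu t-d_G(u,v))/\sigma$ converges to a multiple of the GUE Tracy--Widom distribution. A natural first step is to prove that $W$ is asymptotically independent of the rescaled passage times. Identity \eqref{eq:ibp} would then take the form of a Gaussian integration by parts.

Finally, the hypothesis $r\ge\log^3n$ comes from the reduction to the layered model. It would be interesting to prove both statements of Theorem~\ref{thm:main} down to the connectivity threshold, and for pairs joined by a segment that runs along a side of $\SR$.

\begin{thebibliography}{99}

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124, 2026.

\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, \emph{J. Amer. Math. Soc.} 12, pp.~1119--1178, 1999.

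\bibitem{Bakhtin} Y.~Bakhtin, Inviscid Burgers equation with random kick forcing in noncompact setting, \emph{Electron. J. Probab.} 21, no.~37, 2016.

\bibitem{BCK} Y.~Bakhtin, E.~Cator and K.~Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27, pp.~193--238, 2014.

\bibitem{BCS} M.~Bal\'azs, E.~Cator and T.~Sepp\"al\"ainen, Cube root fluctuations for the corner growth model associated to the exclusion process, \emph{Electron. J. Probab.} 11, pp.~1094--1132, 2006.

\bibitem{BSS1} R.~Basu, V.~Sidoravicius and A.~Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143, 2023.

\bibitem{BSS2} R.~Basu, V.~Sidoravicius and A.~Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214, 2026.

\bibitem{CG} E.~Cator and P.~Groeneboom, Second class particles and cube root asymptotics for Hammersley's process, \emph{Ann. Probab.} 34, pp.~1273--1295, 2006.

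\bibitem{DMPP} J.~D\'iaz, D.~Mitsche, G.~Perarnau and X.~P\'erez-Gim\'enez, On the relation between graph distance and Euclidean distance in random geometric graphs, arXiv:1404.4757, 2014.

\bibitem{DGM} K.~Dubin, C.~Gorski and M.~Michelen, The geometry of the giant component of random geometric graphs, arXiv:2606.01627, 2026.

\bibitem{Ellis} R.~B.~Ellis, J.~L.~Martin and C.~Yan, Random geometric graph diameter in the unit ball, \emph{Algorithmica} 47, pp.~421--438, 2007.

\bibitem{Friedrich} T.~Friedrich, T.~Sauerwald and A.~Stauffer, Diameter and broadcast time of random geometric graphs in arbitrary dimensions, \emph{Algorithmica} 67, pp.~65--88, 2013.

\bibitem{GK} Y.~Gu and T.~Komorowski, Another look at the Bal\'azs--Quastel--Sepp\"al\"ainen theorem, arXiv:2203.03733, 2022.

\bibitem{GQ} Y.~Gu and J.~Quastel, Integration by parts and invariant measure for KPZ, arXiv:2409.08465, 2024.

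\bibitem{Johansson} K.~Johansson, Transversal fluctuations for increasing subsequences on the plane, \emph{Probab. Theory Related Fields} 116, pp.~445--456, 2000.

\bibitem{KPZ} M.~Kardar, G.~Parisi and Y.-C.~Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56, pp.~889--892, 1986.

\bibitem{KBD} A.~P.~Kartun-Giles, M.~Barthelemy and C.~P.~Dettmann, The shape of shortest paths in random spatial networks, arXiv:1906.04314, 2019.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{LKV} X.~Liu, R.~Kooij and P.~Van Mieghem, Where are the shortest-path nodes in spatial networks?, arXiv:2611.14152, 2026.

\bibitem{NP} C.~M.~Newman and M.~S.~T.~Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} 23, pp.~977--1005, 1995.

\bibitem{Penrose} M.~Penrose, \emph{Random Geometric Graphs}, Oxford University Press, 2003.

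\end{thebibliography}
\end{document}
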